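# Full symplectic fillings by thin convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\subset\mathbb R^4$ be a smooth strongly convex body, and let $M$ be a compact connected symplectic $4$-manifold, possibly with smooth boundary. We prove that once $K$ is stretched far enough along a symplectic plane, volume is the only obstruction to embedding any number of equal copies of it into $M$. This extends ellipsoid embedding stability to convex bodies without any symmetry. It also confirms Schlenk's packing stability conjecture, for all such targets, on an open set of domains that contains a linear image of every smooth strongly convex body. The proof writes a return map on the boundary as a twist times a product of commutators, and absorbs the commutators in the handles of a hyperelliptic curve.

## 1. Introduction

### 1.1. Thin convex bodies

Throughout, $M$ is a compact connected symplectic $4$-manifold, possibly with smooth boundary. If $X$ is a compact symplectic domain and $c>0$, then $c\cdot X$ denotes $X$ with its symplectic form multiplied by $c$. We set
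$$p_k(X,M)=\sup_c\frac{k\operatorname{vol}(c\cdot X)}{\operatorname{vol}(M)}\in[0,1],$$
where $c$ ranges over the numbers for which $k$ disjoint copies of $c\cdot X$ embed symplectically into the interior of $M$. We say that $X$ *fully fills* $M$ if $p_1(X,M)=1$. We say that *packing stability* holds if $p_k(X,M)=1$ for all large $k$.

Biran [Bir99] discovered packing stability for balls. McDuff and Schlenk [MSc12] showed that the ellipsoid $E(1,a)$ fully fills a ball for all $a\ge(17/6)^2$. Buse and Hind [BH13] proved that sufficiently thin ellipsoids fully fill any closed rational symplectic manifold. Edtmair [Edt25a] established this *ellipsoid embedding stability* for every $M$ as above.

Thus in dimension four the target may be arbitrary. Much less is known about the source. Schlenk conjectured that packing stability holds for every bounded domain $X$; see [Sch] and [CMM, §1.1]. Some hypothesis on the shape is needed, since Cristofaro-Gardiner, Magill and McDuff [CMM] found toric domains diffeomorphic to $T^2\times D^2$ of which no finite number fully fill a ball. The positive results known to us concern toric sources. They rest on polarizations [Bir01, Ops13] or on a reduction to ball packings [MSc12, Cri19]. A convex domain need not be symplectomorphic to a toric one [Hut24], and the flow on its boundary may be chaotic.

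This raises the problem of whether embedding stability is special to symmetric shapes or holds for convex bodies in general. We settle it for smooth *strongly convex* bodies, meaning those whose boundary has positive definite second fundamental form.

Let $(w,z)$ be the coordinates on $\mathbb C^2=\mathbb R^4$, let $\sigma_w,\sigma_z$ be the standard area forms of the two factors, and put
$$\Omega_T=T\sigma_w+\sigma_z,\qquad \omega_0=\Omega_1 .$$
Passing from $\omega_0$ to $\Omega_T$ is the same as stretching the $w$-plane by $\sqrt T$. Every constant symplectic form on $\mathbb R^4$ becomes a positive multiple of some $\Omega_T$ with $T\ge1$ after an orthogonal change of coordinates. We call $T$ its *eccentricity*.

**Theorem A** (Embedding stability for convex bodies). *Let $K\subset\mathbb R^4$ be a smooth strongly convex body. For every $M$ there exists $T_0$ such that*
$$p_k\big((K,\omega),M\big)=1$$
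*for all $k\ge1$ and all constant symplectic forms $\omega$ of eccentricity at least $T_0$. The same $T_0$ can be used for all bodies in a $C^\infty$ neighbourhood of $K$.*

When $K$ is the Euclidean ball, this is ellipsoid embedding stability. For general $K$ the statement appears to be new even when $M$ is a ball and $k=1$.

**Corollary** (An open set of full fillings). *There is a $C^\infty$ open set $\mathcal O$ of convex bodies in $(\mathbb R^4,\omega_0)$, containing a linear image of every smooth strongly convex body, such that each $X\in\mathcal O$ has the following properties.*

1. *$X$ fully fills a ball.*
2. *Packing stability holds for $X$ and every $M$.*
3. *The ECH capacities satisfy $c_k(X)<2\sqrt{k\operatorname{vol}(X)}$ for all $k\ge1$.*

Assertion (2) is Schlenk's conjecture for these domains and targets. Hutchings [Hut22, §1.3] suggested that (3) holds for all dynamically convex domains.

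### 1.2. Arbitrary convex bodies

Schlenk [Sch05] proved that long ellipsoids and long polydisks fill any target asymptotically. Theorem A implies that this holds uniformly over all convex bodies, with no regularity assumption. Let $c_G$ denote the Gromov width.

**Theorem B** (Uniform asymptotic filling). *For every $M$ and $\varepsilon>0$ there exists $\delta>0$ such that every convex body $K\subset(\mathbb R^4,\omega_0)$ with $c_G(K)^2\le\delta\operatorname{vol}(K)$ satisfies $p_k(K,M)\ge1-\varepsilon$ for all $k\geq 1$.*

### 1.3. Overview of the proofs

A stretched convex body turns out to be the subgraph of a time-dependent Hamiltonian $H$ on a disk. The time-one map of $H$ is a return map of the characteristic flow on the boundary. Suppose that this map differs from an integrable twist by a product of $g$ commutators. We can then cancel the difference by attaching a flat disk bundle over a surface of genus $g$ and arbitrarily small area. The result has the same boundary as a toric domain with $g$ handles.

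In Section 3 we embed a toric domain with $g$ handles into a shorter toric domain with almost no loss of volume. The number $g$ may be a fixed positive multiple of the length $T$. In Section 4 we show that a Hamiltonian of the form $TH$, with $H$ close to a radial function, needs only $\varepsilon T$ commutators. Applying these two results finitely many times leads to a long ellipsoid. Sections 5 and 6 bring a stretched convex body into the required form, and Section 7 concludes.

Several ingredients come from earlier work. The commutator count uses Edtmair's quantitative form [Edt25b] of Banyaga's perfectness theorem [Ban78]. Edtmair introduced its use in embedding problems in [Edt25a], where it serves to decompose the target. Domains are described as subgraphs in [Edt24, Edt25a]. For fillings of symplectic fibrations over the circle, and for flat area-preserving bundles, see [Eli04, KM05]. Our domain with handles is a version of Biran's disk bundle over a polarizing curve [Bir01], in which Opshtein found volume-filling ellipsoids [Ops13]. Ramified covers of ellipsoids are used for a related purpose in [OS24].

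### 1.4. Discussion and open problems

Our threshold $T_0$ is not effective. We also do not prove packing stability for convex bodies that are not thin. Stacking $k$ copies of a body multiplies the number of available handles by about $k$, but it may do the same to the number of commutators.

**Question.** Does packing stability hold for every smooth strongly convex body in $(\mathbb R^4,\omega_0)$?

Exact filling uses smoothness and strong convexity. For polydisks and polytopes we obtain only Theorem B. Dimension four enters through Theorem 2.4 below and through the integrability of autonomous Hamiltonians in the plane.

## 2. Subgraphs and Hamiltonian diffeomorphisms

This section fixes notation and records the three theorems that we import. Let $\mathbb T=\mathbb R/\mathbb Z$ and write
$$s=\pi|w|^2,\quad t=\frac{\arg w}{2\pi},\qquad x=\pi|z|^2,\quad \theta=\frac{\arg z}{2\pi},\qquad y=1-x .$$
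Then $\sigma_w=ds\wedge dt$ and $\sigma_z=dx\wedge d\theta$. Let $\mathbb D=\{x\le1\}$, with interior $\mathbb D^\circ$.

Hamiltonian vector fields are defined by $\iota_{X_H}\omega=dH$, and $\varphi_H^t$ denotes the flow. For an open subset $U$ of the plane, $\operatorname{Ham}_c(U)$ is the group of time-one maps of compactly supported Hamiltonians. The Calabi homomorphism sends $\varphi^1_H$ to the space-time integral $\int H$. We denote its kernel by $\operatorname{Ham}^0_c(U)$.

A continuous function $H:\mathbb T\times\mathbb D\to\mathbb R$ is *admissible* if it is smooth and positive on $\mathbb T\times\mathbb D^\circ$ and vanishes on $\mathbb T\times\partial\mathbb D$. We associate to it the domain and the slit domain
$$X(H)=\{z\in\mathbb D,\ s\le H(t,z)\},\qquad D(H)=\{z\in\mathbb D^\circ,\ 0<t<1,\ 0<s<H(t,z)\}.$$
Both carry $\omega_0$ and have volume $\int H$. Note that $(X(H),\Omega_T)$ is symplectomorphic to $X(TH)$.

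A *profile* is a smooth function $f:[0,1]\to\mathbb R$ with $f(1)=0$ and $f'<0$ everywhere. We regard it as the admissible Hamiltonian $f(x)$. The profile $a(1-x)$ gives the ellipsoid $E(1,a)$.

For domains $X,Y$ of equal volume, we write $X\preceq Y$ if every compact subset of $\operatorname{int}X$ has a neighbourhood that embeds symplectically into $c\cdot\operatorname{int}Y$, for every $c>1$. This relation is transitive and invariant under scaling. If $X$ is convex, it implies $p_k(X,M)\ge p_k(Y,M)$.

The next lemma is a variant of constructions in [Tra95, Sch05].

**Lemma 2.1.** *If $H$ is admissible, then every compact subset $C\subset\operatorname{int}X(H)$ embeds symplectically into $D(H)$.*

*Proof.* We may enlarge $C$ so that it is invariant under $w\mapsto\lambda w$ for $0\le\lambda\le1$. Write $w=a+ib$, and choose $L$ with $|w|<L$ on $C$.

Given $\delta>0$, choose a function $\kappa(b)$ supported in $(-\delta,\delta)$ with $\kappa(0)=0$, $\kappa'(0)=L$ and $\kappa'\ge-\delta$. Choose $\beta(a)\in[0,1]$ equal to $0$ for $a\le-\delta$ and to $1$ for $a\ge0$. Let $\alpha$ be the time-one map of $\beta(a)\kappa(b)$. It is supported in the half-strip $\{a\ge-\delta,\ |b|\le\delta\}$ and maps the ray $[0,\infty)$ onto $[L,\infty)$.

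The map $\alpha^{-1}$ increases $a$ by at most $\delta$. Hence $\alpha^{-1}(w)$ lies within $3\delta$ of the segment from $0$ to $w$. For small $\delta$, the map $\alpha^{-1}\times\operatorname{id}$ therefore sends $C$ into $\operatorname{int}X(H)$. The image avoids $[0,\infty)\times\mathbb C$, so it lies in $D(H)$. ∎

The maps $(s,t)\mapsto(ks,(t+i)/k)$, for $0\le i<k$, now show that
$$\bigsqcup_{i=1}^kE(1,a)\preceq E(1,ka).\tag{2.1}$$

**Theorem 2.2** (Edtmair [Edt25b]; see [Edt25a, Theorem 2.1]). *Let $U\Subset V$ be bounded connected open subsets of the plane. There are an integer $m_0$ and a $C^\infty$ neighbourhood of the identity in $\operatorname{Ham}^0_c(U)$ all of whose elements are products of $m_0$ commutators in $\operatorname{Ham}_c(V)$.*

**Theorem 2.3** (Edtmair [Edt25a]). *For every $M$ there exists $a_0$ such that $E(1,a)$ fully fills $M$ for all $a\ge a_0$.*

When $M$ is a ball, [MSc12] can be used in place of Theorem 2.3.

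**Theorem 2.4** (Gromov [Gro85]; see [MSa12, Theorem 9.4.2]). *Let $\Omega$ be a symplectic form on $\mathbb R^4$ that equals $\omega_0$ outside a compact star-shaped set. Given any neighbourhood of this set, there is a symplectomorphism $(\mathbb R^4,\Omega)\to(\mathbb R^4,\omega_0)$ equal to the identity outside that neighbourhood.*

## 3. Absorbing commutators in handles

The goal of this section is an embedding criterion in terms of commutator length. Let $H$ be admissible and let $f$ be a profile. We say that $H$ is *within $g$ commutators of $f$* if it is a uniform limit of smooth functions $\hat H:[0,1]\times\mathbb D\to\mathbb R$ such that

- $\hat H=f$ near $[0,1]\times\partial\mathbb D$;
- $\varphi_f^1\circ(\varphi^1_{\hat H})^{-1}$ is a product of $g$ commutators in $\operatorname{Ham}_c(\mathbb D^\circ)$.

The Calabi homomorphism vanishes on commutators, so this forces $\int H=\int f$.

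**Theorem 3.1** (Commutator criterion). *Let $f$ be a profile with $-f'>4g+2$. If $H$ is within $g$ commutators of $f$, then $X(H)\preceq2\cdot X(f/4)$.*

For $f=a(1-x)$ the right-hand side is $E(2,a/2)$.

We first construct the handles. Let $\Sigma$ be a compact surface with an area form and a distinguished boundary circle. Choose collar coordinates $s\le0$, $t\in\mathbb T$ at this circle in which the area form is $ds\wedge dt$. Attach the cylinder $\{s\ge0\}$ to obtain a surface $\widehat\Sigma$. For $\delta>0$ put
$$N(\Sigma,\delta)=(\Sigma\times\mathbb D)\cup\{z\in\mathbb D,\ 0\le s\le f(x)+2\delta\}\subset\widehat\Sigma\times\mathbb C,$$
with the product symplectic form.

**Lemma 3.2.** *Suppose that $-f'>4g+2$, and let $c>1$. There are $\delta>0$ and a connected surface $\Sigma$ of genus $g$ such that $N(\Sigma,\delta)$ embeds symplectically into the interior of the dilated domain $Y=\sqrt{2c}\,X(f/4)\subset\mathbb C^2$.*

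*Proof.* Put $q=2g+1$ and $u=f/2$, so that $-u'>q$. For $\lambda\ge1$ let
$$X_\lambda=\{x\le\lambda,\ s\le\lambda u(x/\lambda)\}.$$
Fix $1<a<b<c$.

*Step 1: A symplectic graph.* In the $(s,x)$-plane, the boundary of $X_b$ is a graph over $0\le s\le bu(0)$ with slope in $(-1/q,0)$. Flatten this graph slightly at both ends and extend it by zero. This gives a compactly supported function $\xi:[0,\infty)\to[0,\infty)$ with the following properties:

- $\sqrt\xi$ is smooth, $\xi$ is constant near $0$, and $-1/q<\xi'\le0$;
- no point $(s,\xi(s))$ lies in the $(s,x)$-image of $X_a$;
- for $s\in\operatorname{supp}\xi$, the point $(s,\xi(s))$ lies in the image of $\operatorname{int}X_c$.

Choose $\delta>0$ so small that $\xi$ is constant on $[0,\delta]$ and
$$af(x/a)>f(x)+3\delta\qquad(0\le x\le1).\tag{3.1}$$

We define a smooth map $F:\mathbb C\to\mathbb C$. For $s\ge\delta/2$, let $F=\sqrt{\xi(s)/\pi}\;e^{2\pi iqt}$. Put $R=\sqrt{\xi(0)/\pi}$, and choose disjoint closed round disks $D_1,\dots,D_q$ in $\{s<\delta/2\}$. In polar coordinates $(\varrho,\phi)$ about the centre of $D_i$, let $F=\kappa(\varrho)e^{i\phi}$. Here $\kappa$ is non-decreasing, linear near $0$, and equal to $R$ near $\partial D_i$. The winding numbers on the inner circles add up to the one on $\{s=\delta/2\}$. Hence $F$ extends smoothly over the remaining region with $|F|=R$.

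Write $F^*\sigma_z=J\sigma_w$. On the three regions we have $J=q\xi'$, $J\ge0$ and $J=0$ respectively. Thus $J>-1$, and the graphs
$$\Delta_\tau=\{z=\tau F(w)\},\qquad0\le\tau\le1,$$
are symplectic. They coincide outside a compact subset of $\operatorname{int}X_c$.

Such a family is induced by a Hamiltonian isotopy compactly supported in $\operatorname{int}X_c$. Indeed, take a Hamiltonian vanishing on $\Delta_\tau$ whose vector field along $\Delta_\tau$ is the component of the velocity symplectically orthogonal to $\Delta_\tau$. It follows that $\operatorname{int}X_c\setminus\Delta_1$ is symplectomorphic to $\operatorname{int}X_c\setminus\{z=0\}$.

*Step 2: The double cover.* The latter space has fundamental group $\mathbb Z$. The locally symplectic map $(x,\theta)\mapsto(x/2,2\theta)$ identifies its connected double cover with $\operatorname{int}Y\setminus\{z=0\}$. Therefore the connected double cover of $\operatorname{int}X_c\setminus\Delta_1$ embeds symplectically into $\operatorname{int}Y$. This cover is given by $\zeta^2=F(w)-z$.

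Let $Z$ be the part of $X_a$ where $w\notin\bigcup_i\operatorname{int}D_i$. On $Z$ we have $|z|<|F(w)|$. So $Z$ avoids $\Delta_1$, and $1-z/F(w)$ has a single-valued square root on $Z$. Over $Z$, the cover is therefore pulled back from the cover $\zeta^2=F(w)$ of $\mathbb C\setminus\bigcup_i\operatorname{int}D_i$.

Let $\Sigma$ be the part of this last cover lying over $\{s\le\delta/2\}$. It is connected and has Euler characteristic $2-2q$. Since $q$ is odd, it has $q+1$ boundary circles. Its genus is thus $g$.

The part lying over $\{s\ge\delta/2\}$ is a cylinder with coordinates $2s-\delta$ and $t/2$. By (3.1), the preimage of $Z$ contains $N(\Sigma,\delta)$. ∎

*Proof of Theorem 3.1.* Fix $c>1$, and let $N=N(\Sigma,\delta)\subset\operatorname{int}Y$ be given by Lemma 3.2. We change the symplectic form inside $N$ so that $N$ contains $D(H)$.

*Step 1: The boundary Hamiltonian.* Choose $\hat H$ as in the definition with $|\hat H-H|<\delta$. Let $G$ be the compactly supported Hamiltonian generating $\varphi^t_f\circ(\varphi^t_{\hat H})^{-1}$. Then
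$$G_t=f-\hat H_t\circ(\varphi_G^t)^{-1}<f+\delta .$$
The map
$$(s,t,z)\mapsto\big(s+G_t(\varphi_G^t(z)),\,t,\,\varphi_G^t(z)\big)$$
preserves $ds\wedge dt+\sigma_z$. It embeds $D(H)$ into $\{0<t<1,\ G<s<f+\delta\}$.

We make $G$ periodic by a change of time. Choose a smooth non-decreasing function $\rho:[0,1]\to[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. We require $\rho'>0$ wherever $0<\rho<1$, and $\rho'\cdot(f+\delta)<f+2\delta$ everywhere. Put $\tilde G_t=\rho'(t)G_{\rho(t)}$. This Hamiltonian is smooth on $\mathbb T\times\mathbb D$, is less than $f+2\delta$, and has the same time-one map as $G$.

The area-preserving substitution $(s,\rho(t))\mapsto(\rho'(t)s,t)$ now embeds $D(H)$ into
$$W=\{\tilde G\le s\le f+2\delta\}\subset\mathbb R\times\mathbb T\times\mathbb D .$$

*Step 2: The form over $\Sigma$.* The map $\varphi^1_{\tilde G}$ is a product of $g$ commutators. Hence there is a flat $\mathbb D$-bundle over $\Sigma$, with holonomy in $\operatorname{Ham}_c(\mathbb D^\circ)$, whose holonomy is $\varphi^1_{\tilde G}$ around the distinguished boundary circle and trivial around the others. Let $\tau$ be the closed $2$-form that equals $\sigma_z$ in all flat local trivializations.

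Near the undistinguished circles, we trivialize the bundle so that $\tau=\sigma_z$. Near the distinguished circle, we use the isotopy $\varphi^t_{\tilde G}$ to trivialize it so that $\tau=\sigma_z+d\tilde G\wedge dt$.

The group of compactly supported area-preserving diffeomorphisms of an open disk is contractible, by Smale's theorem [Sma59] and Moser's argument. So these trivializations extend over $\Sigma$, and we may take the extension to be the given product structure near $\partial\mathbb D$. We thereby regard $\tau$ as a form on $\Sigma\times\mathbb D$.

Let $\Omega$ be the sum of $\tau$ and the area form of $\Sigma$. It is symplectic, because it is a product form in flat trivializations.

*Step 3: The form over the cylinder.* Choose $\vartheta\in(0,1)$ with $\tilde G\le\vartheta(f+2\delta)$. Choose $\chi:[0,1]\to[0,1]$ equal to $1$ near $0$ and to $0$ near $1$, with $-1/\vartheta<\chi'\le0$. The function
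$$S=s+\chi\Big(\frac{s}{f+2\delta}\Big)\tilde G$$
satisfies $\partial_sS>0$. Hence $(s,t,z)\mapsto(S,t,z)$ is a diffeomorphism from $\{0\le s\le f+2\delta\}$ onto $W$. On this part of $N$ we define $\Omega=dS\wedge dt+\sigma_z$.

Near $s=0$ this agrees with the form of Step 2. Near $\partial N$, the form $\Omega$ is the original one. It therefore extends by $\omega_0$ to a symplectic form on $\mathbb R^4$ that is standard outside a compact subset of $\operatorname{int}Y$.

Since $Y$ is star-shaped, Theorem 2.4 shows that $(\operatorname{int}Y,\Omega)$ is symplectomorphic to $(\operatorname{int}Y,\omega_0)$. By Step 1, it contains $D(H)$. Lemma 2.1 completes the proof. ∎

## 4. Counting commutators

We show that a stretched perturbation of a profile satisfies the hypothesis of Theorem 3.1. The Hamiltonians arising from smooth domains need not be smooth at $\partial\mathbb D$, so we use weighted norms. For a smooth function $F$ on $\mathbb D^\circ$, put
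$$\|F\|_r=\|F\|_{C^r(\{y\ge1/4\})}+\max_{i+j\le r}\ \sup_{0<y\le1/2}\ y^{-1}\big|(y\partial_y)^i\partial_\theta^jF\big| .$$
For time-dependent $F$ we also take the supremum over time.

This norm is finite if $F$ is smooth on $\mathbb D$ and vanishes on $\partial\mathbb D$. Composition with a twist $(x,\theta)\mapsto(x,\theta+\psi(x))$ multiplies it by at most a constant depending on $\|\psi\|_{C^r([0,1])}$.

**Theorem 4.1.** *There is an integer $r$ with the following property. For all $B,\varepsilon>0$ there exist $\eta,T_1>0$ such that the following holds. Let $h$ be a profile with $\|h\|_{C^{r+1}}\le B$, and let $H$ be admissible with*
$$\int H=\int h,\qquad\|H-h\|_r\le\eta .$$
*Then $TH$ is within $\lfloor\varepsilon T\rfloor$ commutators of $Th$ for all $T\ge T_1$.*

We need a form of Theorem 2.2 that is uniform up to the boundary.

**Lemma 4.2.** *There exist integers $m,r$ and a number $\delta_0>0$ with the following property. If $F$ is compactly supported in $[0,1]\times\mathbb D^\circ$, with $\int F=0$ and $\|F\|_r\le\delta_0$, then $\varphi_F^1$ is a product of $m$ commutators in $\operatorname{Ham}_c(\mathbb D^\circ)$.*

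*Proof.* Let $\ell=-\log y$. For integers $j\ge0$ define
$$U_j=\{|\ell-j|<0.8\},\qquad V_j=\{|\ell-j|<0.9\}.$$
These sets are disks for $j=0$ and annuli otherwise. The $V_j$ with $j$ of a fixed parity are disjoint.

For $j\ge1$, the conformally symplectic map $\Lambda_j(y,\theta)=(e^{1-j}y,\theta)$ takes $(U_1,V_1)$ to $(U_j,V_j)$. It conjugates the flow of a Hamiltonian $P$ on $V_j$ to that of $e^{j-1}P\circ\Lambda_j$ on $V_1$. The $C^r$ norm of the latter is at most $C\|P\|_r$. Here and below, $C$ is independent of $j$.

Apply Theorem 2.2 to $(U_0,V_0)$ and $(U_1,V_1)$, with a common $m_0$. Choose $r$ so that both resulting neighbourhoods contain a $C^{r-2}$ neighbourhood of the identity. It suffices to write
$$\varphi_F^1=\prod_{j\text{ even}}\beta_j\cdot\prod_{j\text{ odd}}\beta_j,\qquad\beta_j\in\operatorname{Ham}^0_c(U_j),\tag{4.1}$$
with finitely many nontrivial factors, each within $C\delta_0$ of the identity in $C^{r-2}$ after rescaling. Commutators with disjoint supports can be merged, so (4.1) gives the lemma with $m=2m_0$.

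Choose a cutoff $\chi\geq 0$ supported in $(-0.6,0.6)$ and equal to $1$ on $[-0.5,0.5]$. Put $F^0=\sum_{j\text{ even}}\chi(\ell-j)F$. For small $\delta_0$, the flow of $F^0$ changes $\ell$ by less than $0.1$. The isotopy $(\varphi^t_{F^0})^{-1}\varphi_F^t$ is generated by $(F-F^0)\circ\varphi^t_{F^0}$. This function is supported in the sets $\{|\ell-j|<0.6\}$ with $j$ odd. Hence
$$\varphi_F^1=\prod_{j\text{ even}}\alpha_j\cdot\prod_{j\text{ odd}}\alpha_j,$$
where $\alpha_j$ is generated by a Hamiltonian supported in $\{|\ell-j|<0.6\}$ whose rescaled $C^{r-1}$ norm is at most $C\delta_0$.

It remains to remove the Calabi invariants $c_j$ of the $\alpha_j$. They satisfy $|c_j|\le C\delta_0e^{-2j}$ and $\sum_jc_j=0$. Put $d_j=\sum_{i>j}c_i$, so that $|d_j|\le C\delta_0e^{-2j}$ and $d_{-1}=0$.

For $j\geq 0$, let $\gamma_j$ be the time-one map of the multiple of $\chi(10(\ell-j-\tfrac12))$ that has integral $d_j$. Let $\gamma_{-1}=\operatorname{id}$. Then $\gamma_j$ is supported in $U_j\cap U_{j+1}$ and is within $C\delta_0$ of the identity after rescaling. Set
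$$\beta_j=\alpha_j\gamma_j\gamma_{j-1}^{-1}\quad(j\text{ even}),\qquad\beta_j=\gamma_j\gamma_{j-1}^{-1}\alpha_j\quad(j\text{ odd}).$$
The Calabi invariant of $\beta_j$ is $c_j+d_j-d_{j-1}=0$. The $\gamma_j$ cancel in the product, so (4.1) holds. ∎

*Proof of Theorem 4.1.* Take $m,r,\delta_0$ from Lemma 4.2, and assume $\eta\le1$. Fix a smooth radial function $b$, compactly supported in $\mathbb D^\circ$, with integral $1$. Fix a smooth function $\chi$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$.

For small $\nu>0$ put
$$E=\chi(y/\nu)(H-h)-\kappa b,\qquad\hat H=T(h+E),$$
where the constant $\kappa$ is chosen so that $\int E=0$. As $\nu\to0$, we have $\kappa\to0$ and $\hat H\to TH$ uniformly. Moreover $\|E\|_r\le C\eta$, with $C$ independent of $\nu$.

Write $E_t=E^0_t+e(t)b$, where each $E^0_t$ has integral zero over $\mathbb D$. Then $|e|\le C\eta$ and $\int_0^1e=0$. Let $R_t$ be the flow of the radial Hamiltonian $T(h+e(t)b)$. It consists of twists, and $R_1=\varphi^1_{Th}$. The isotopy $\psi_t=R_t^{-1}\varphi^t_{\hat H}$ is generated by $TE^0_t\circ R_t$.

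Put $T_1=2m/\varepsilon$. For $T\ge T_1$ let $n=\lceil T/T_1\rceil$ and $t_i=i/n$. Then $T/n\le T_1$ and $nm\le\varepsilon T$. The map $R_{t_i}\psi_{t_{i+1}}\psi_{t_i}^{-1}R_{t_i}^{-1}$ is the time-one map of
$$F^i_\tau=\frac Tn\,E^0_t\circ R_tR_{t_i}^{-1},\qquad t=t_i+\frac\tau n,\quad0\le\tau\le1 .$$

The twist $R_tR_{t_i}^{-1}$ has an angle function of $C^r$ norm at most $T_1(B+C)$. Hence $\|F^i\|_r\le C(B,T_1)\eta$. We choose $\eta$ so that this is at most $\delta_0$. Since $\int F^i=0$, Lemma 4.2 applies to each $F^i$.

Twists normalize $\operatorname{Ham}_c(\mathbb D^\circ)$, so $\psi_1$ is a product of $nm$ commutators. The same then holds for $\varphi^1_{Th}(\varphi^1_{\hat H})^{-1}=R_1\psi_1^{-1}R_1^{-1}$. ∎

**Corollary 4.3.** *Let $h$ be a profile, let $H_j$ be admissible with $\|H_j-h\|_r\to0$, and let $T_j\to\infty$. For large $j$ we have $X(T_jH_j)\preceq c\cdot E(1,a_j)$, where $c$ is a constant and $a_j\to\infty$.*

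*Proof.* Let $h_1$ be the linear profile with the same integral as $h$, and put $h_\tau=(1-\tau)h+\tau h_1$. Consider the family of profiles $\lambda h_\tau$ with $\lambda\in[\frac12,2]$ and $\tau\in[0,1]$. Their $C^{r+1}$ norms are at most some $B$, and their derivatives are at most some $-\mu<0$.

Apply Theorem 4.1 with $\varepsilon=\mu/8$. For large $T$ we have $4\lfloor\varepsilon T\rfloor+2<\mu T$. Theorem 3.1 therefore gives
$$X(TH)\preceq2\cdot X(Tf/4)\tag{4.2}$$
whenever $f$ belongs to the family, $\int H=\int f$, and $\|H-f\|_r\le\eta$. The lower bound on $T$ is independent of $f$ and $H$.

Let $\lambda_j=\int H_j/\int h$, which tends to $1$. Fix $n$ with $2\|h_1-h\|_r\le n\eta$. Apply (4.2) first to the pair $(H,f)=(H_j,\lambda_jh)$, and then to the pairs $(\lambda_jh_{i/n},\lambda_jh_{(i+1)/n})$ for $0\le i<n$. At each step $T$ is divided by $4$. For large $j$ we obtain
$$X(T_jH_j)\preceq2^{n+1}\cdot X(4^{-n-1}T_j\lambda_jh_1).$$
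The right-hand side is an ellipsoid of the required form. ∎

## 5. Stretched domains as subgraphs

We say that domains $U_j$ *converge smoothly* to $X$ if they are the images of $X$ under embeddings of a neighbourhood of $X$ that converge to the inclusion in $C^\infty$. This section proves the following normal form. For domains close to a ball, a related description appears in [Edt24]. Here we need control as the form degenerates.

**Proposition 5.1.** *Let $h$ be a profile, let $U_j$ converge smoothly to $X(h)$, and let $T_j\to\infty$. For large $j$, the domain $(U_j,\Omega_{T_j})$ is symplectomorphic to $A_j\cdot X(T_jH_j)$, where $A_j\to1$, $H_j$ is admissible, and $\|H_j-h\|_r\to0$ for every $r$.*

*Proof.* Extend $h^{-1}$ to a smooth function $\xi$ on $[0,\infty)$ with $\xi'<0$, and put $\rho=x-\xi(s)$. Then $X(h)=\{\rho\le0\}$. We can write $U_j=\{\rho_j\le0\}$, where $\rho_j-\rho$ has support in a fixed compact set and tends to zero in $C^\infty$. Let $\Gamma=\{w=0,\ x=1\}$.

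*Step 1: A closed characteristic near $\Gamma$.* Let $(V_j,W_j)$ be the $w$- and $z$-components of the Hamiltonian vector field of $\rho_j$ with respect to $\omega_0$. They converge to $(V,-\partial_\theta)$, where $V$ is the Hamiltonian vector field of $-\xi(s)$ in the $w$-plane.

With respect to $\Omega_{T_j}$, the Hamiltonian vector field of $\rho_j$ is $(T_j^{-1}V_j,W_j)$. This converges to $(0,-\partial_\theta)$. Near $\Gamma$, use $w$ as a coordinate on the section $\partial U_j\cap\{\theta=0\}$. The return map has the form
$$w\mapsto w+T_j^{-1}Q_j(w),$$
where $Q_j(w)$ is the integral of $V_j$ along the trajectory. By smooth dependence of flows, $Q_j\to V$ in $C^1$ near $0$.

Since $\xi'(0)\neq0$, the origin is a nondegenerate zero of $V$. Hence $Q_j$ has a zero $w_j\to0$. The corresponding closed characteristics converge smoothly to $\Gamma$. Along them $V_j$ tends to zero with all derivatives. So they have the form
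$$w=w_j+T_j^{-1}\beta_j(\theta),\qquad x=x_j(\theta),$$
with $\beta_j\to0$ and $x_j\to1$ in $C^\infty$.

*Step 2: Moving the characteristic to $\Gamma$.* First translate by $-w_j$. Next apply the time-one map, with respect to $\Omega_{T_j}$, of $\chi\cdot\sigma_w(w,\beta_j(\theta))$. Here $\chi$ is a fixed cutoff supported near $\Gamma$ and equal to $1$ on a smaller neighbourhood. These maps converge smoothly to the identity. Near $\Gamma$, the flow satisfies $\dot\theta=0$ and $\dot w=-T_j^{-1}\beta_j(\theta)$. It therefore moves the characteristic into $\{w=0\}$.

An area-preserving map of the $z$-plane, converging smoothly to the identity, then takes it to a round circle of area $A_j\to1$. Finally, dilate $\mathbb C^2$ by $A_j^{-1/2}$.

The modified domains still converge smoothly to $X(h)$, and we keep the notation $U_j,\rho_j$. Now $\Gamma$ is a characteristic of $\partial U_j$. Along $\Gamma$, the tangent space of $\partial U_j$ is the symplectic orthogonal of $T\Gamma$, which contains the $w$-plane. So both $\rho_j$ and its $w$-derivative vanish on $\Gamma$.

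*Step 3: Solving for $s$.* On the region $x\ge1/4$, Taylor's formula gives
$$\rho_j=-(1-a_j)\,y+s\,\kappa(s)+b_j(w,w),\qquad\kappa(s)=\frac{1-\xi(s)}s>0 .$$
Here $a_j$ is a function, $b_j$ is a field of bilinear forms, and both tend to zero in $C^\infty$ on compact sets. For large $j$, it follows that $U_j\cap\{y\le0\}=\Gamma$. It also follows that $|w|^2\le Cy$ on $U_j\cap\{x\ge1/4\}$.

For $0<y\le3/4$, substitute $y=v^2$ and $w=v\zeta$. Then
$$\rho_j/y=-1+a_j+\pi|\zeta|^2\kappa(\pi v^2|\zeta|^2)+b_j(\zeta,\zeta).$$
This is a smooth function of $(v,\zeta,\theta)$ up to $v=0$, and it converges in $C^\infty$ for bounded $\zeta$. The limit has positive derivative with respect to $|\zeta|^2$. It vanishes exactly where $\pi|\zeta|^2=h(1-v^2)/v^2$.

By the implicit function theorem, $U_j$ is given on this region by $s\le H_j(t,z)$, where $H_j/y\to h/y$ in $C^\infty$ as functions of $(t,v,\theta)$. Since $y\partial_y=\frac12v\partial_v$, the weighted part of $\|H_j-h\|_r$ tends to zero.

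On $\{y\ge1/4\}$, the implicit function theorem applies directly to $\rho_j$ and gives $H_j\to h$ in $C^\infty$. Thus $U_j=X(H_j)$, as required. ∎

## 6. The toric limit of a convex body

We now show that stretching makes every strongly convex body nearly toric.

**Proposition 6.1.** *Let $K$ be a smooth strongly convex body, dilated so that its largest slice $K\cap(\{w\}\times\mathbb C)$ has area $1$. There is a profile $h$ with the following property. If $K_j$ converges smoothly to $K$ and $T_j\to\infty$, then for large $j$ the domain $(K_j,\Omega_{T_j})$ is symplectomorphic to $(U_j,\Omega_{T_j})$, where $U_j$ converges smoothly to $X(h)$.*

The proof uses a global and parametric form of the isochore Morse lemma of Colin de Verdière and Vey [CV79].

**Lemma 6.2.** *Let $u_\lambda:\mathbb C\to\mathbb R$, for $\lambda\in\mathbb R^k$, be a smooth family of functions with a nondegenerate minimum at $0$. Suppose that the radial derivative of $u_\lambda$ is positive away from $0$, and that $u_\lambda(z)\to\infty$ as $z\to\infty$, locally uniformly in $\lambda$. Then*
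$$u_\lambda=\nu(\lambda,\pi|\psi_\lambda|^2)$$
*for a smooth family of area-preserving diffeomorphisms $\psi_\lambda$ of $\mathbb C$ and a smooth function $\nu(\lambda,x)$ with $\partial_x\nu>0$.*

*Proof.* All choices below can be made smoothly in $\lambda$, which we suppress. We may assume $u(0)=0$.

The functions $u^\tau=(1-\tau)u+\tau x$ satisfy the same hypotheses. There are vector fields $Z^\tau$ with $du^\tau(Z^\tau)=u-x$. Near $0$ they exist by Hadamard's lemma, because the partial derivatives of $u^\tau$ are local coordinates. Away from $0$ we use a multiple of the gradient, and we patch with a partition of unity.

The flow of $Z^\tau$ carries $u$ to $u^\tau$, and it is complete by properness. We may therefore assume that $u=x$, at the cost of replacing $\sigma_z$ by an area form $p\,\sigma_z$ of infinite total area.

Let $\bar p$ be the average of $p$ over circles about $0$, and put
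$$c(z)=\int_0^1\tau\,(p-\bar p)(e^{2\pi i\tau}z)\,d\tau .$$
Then $\partial_\theta c=p-\bar p$, so $(\bar p-p)\sigma_z=d(c\,dx)$. The Moser vector field associated with the primitive $c\,dx$ is tangent to the circles. We may thus replace $p$ by $\bar p$ without changing $u$.

The function $\bar p$ is smooth and rotation invariant, so it is a smooth function of $x$. The radial diffeomorphism $x\mapsto\int_0^x\bar p$ now makes the area form standard. ∎

*Proof of Proposition 6.1.* Write $K=\{\varrho\le0\}$, where $\varrho$ is smooth with uniformly positive definite Hessian.

*Step 1: The slices.* Each function $\varrho(w,\cdot)$ has a unique minimum, which depends smoothly on $w$. Translate it to the origin and apply Lemma 6.2. This gives
$$\varrho(w,z)=\nu(w,\pi|\psi_w(z)|^2)$$
with each $\psi_w$ area-preserving.

The function $\nu(w,0)=\min_z\varrho(w,z)$ is convex with negative minimum. The projection of $K$ to the $w$-plane is $P=\{\nu(\cdot,0)\le0\}$. For $w\in P$, the area $A(w)$ of the slice solves $\nu(w,A(w))=0$. By the implicit function theorem, $A$ extends smoothly to a neighbourhood of $P$, and $dA\neq0$ along $\partial P$.

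Suppose that $w\pm v\in P$. Strong convexity shows that the slice over $w$ contains the $c|v|^2$-neighbourhood of the Minkowski mean of the slices over $w\pm v$, for a constant $c>0$. The Brunn–Minkowski inequality gives
$$\sqrt{A(w)}\ge\tfrac12\Big(\sqrt{A(w+v)}+\sqrt{A(w-v)}\Big)+c\sqrt\pi\,|v|^2 .$$
Thus $\sqrt A$ has negative definite Hessian in the interior of $P$.

It follows that $A$ has a unique maximum, which is nondegenerate. Along rays from this maximum, $A$ has negative derivative up to and including $\partial P$. After a translation, $-A$ therefore extends from $P$ to a function on $\mathbb C$ satisfying the hypotheses of Lemma 6.2. We obtain $A=\xi(\pi|\phi|^2)$, with $\phi$ area-preserving, $\xi'<0$ and $\xi(0)=1$.

The diffeomorphism $\Phi(w,z)=(\phi(w),\psi_w(z))$ maps $K$ onto $\{x\le\xi(s)\}$. This domain is $X(h)$ for the profile $h=\xi^{-1}$.

*Step 2: Correcting the form.* We have $\Phi_*\Omega_T=\Omega_T+\mu$, where $\mu=\Phi_*\sigma_z-\sigma_z$. The form $\mu$ is closed, is independent of $T$, and vanishes on each plane $\{w\}\times\mathbb C$. A primitive of $\mu$ is exact on each such plane. After subtracting the differential of a function, we obtain a primitive $\beta$ that vanishes on vectors tangent to these planes.

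Consider Moser's equation $\iota_Z(\Omega_T+\tau\mu)=-\beta$ for $0\le\tau\le1$. Split it into its $w$- and $z$-components, and divide the first by $T$:
$$\iota_{Z_w}\sigma_w+T^{-1}\tau(\iota_Z\mu)_w=-T^{-1}\beta,\qquad\iota_{Z_z}\sigma_z+\tau(\iota_{Z_w}\mu)_z=0 .$$
This linear system depends smoothly on $T^{-1}$. At $T^{-1}=0$ it is triangular and invertible, with solution $Z=0$.

So on any compact set the forms $\Omega_T+\tau\mu$ are nondegenerate for large $T$, and $Z\to0$ in $C^\infty$. The time-one maps $\Theta_T$ converge smoothly to the identity and satisfy $\Theta_T^*\Phi_*\Omega_T=\Omega_T$. The domains $U_j=\Theta_{T_j}^{-1}\Phi(K_j)$ have the required properties. ∎

## 7. Proofs of the main results

*Proof of Theorem A.* Suppose that no neighbourhood and threshold work. Then there are bodies $K_j$ converging smoothly to $K$, constant forms $\omega_j$ of eccentricities $T_j\to\infty$, and integers $k_j\ge1$ with
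$$p_{k_j}\big((K_j,\omega_j),M\big)<1 .$$
The group $O(4)$ is compact, and $p_k$ is invariant under scaling. After passing to a subsequence and replacing $K$ by a similar body, we may assume that $\omega_j=\Omega_{T_j}$ and that $K$ is normalized as in Proposition 6.1.

Proposition 6.1, Proposition 5.1 and Corollary 4.3 together give, for large $j$,
$$(K_j,\Omega_{T_j})\preceq c_j\cdot E(1,a_j),\qquad a_j\to\infty .$$
By (2.1),
$$p_{k_j}\big((K_j,\Omega_{T_j}),M\big)\ge p_{k_j}(E(1,a_j),M)\ge p_1(E(1,k_ja_j),M).$$
By Theorem 2.3, the right-hand side equals $1$ for large $j$. This is a contradiction. ∎

*Proof of the Corollary.* Let $\mathcal O$ be the $C^\infty$ interior of the set of smooth strongly convex bodies that fully fill a ball. By Theorem A, it contains the image of any smooth strongly convex body under $(w,z)\mapsto(\sqrt T\,w,z)$ for large $T$. Assertion (1) holds by definition.

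For $X\in\mathcal O$, relation (2.1) gives
$$p_k(X,M)\ge p_k(E(1,1),M)\ge p_1(E(1,k),M).$$
So (2) follows from Theorem 2.3.

For (3), let $B(a)=E(a,a)$ be the ball with the same volume $a^2/2$ as $X$. ECH capacities are monotone under symplectic embeddings and scale linearly with the form. Moreover $c_k(B(a))=da$ for an integer $d\geq 1$ with $d^2+d\le2k$; see [Hut22, §1.1]. Hence
$$c_k(X)\le da<a\sqrt{2k}=2\sqrt{k\operatorname{vol}(X)} .$$
∎

*Proof of Theorem B.* We may assume $\varepsilon<1$. Let $B$ be the Euclidean unit ball. By John's theorem, there is an affine map $L$ with $B\subset LK\subset4B$. Put $\omega=L_*\omega_0$. After an orthogonal change of coordinates, $\omega=c\,\Omega_T$ with $T\ge1$.

Since $(B,\omega)\cong E(c\pi,c\pi T)$, we have
$$c_G(K)\ge c\pi,\qquad\operatorname{vol}(K)\le128\,c^2\pi^2T .$$
The hypothesis therefore gives $T\ge1/(128\delta)$.

The convex bodies between $B$ and $4B$ form a compact set in the Hausdorff topology. So there is a finite list of smooth strongly convex bodies, depending only on $\varepsilon$, such that each possible $LK$ lies in some member $K'$ of the list with $\operatorname{vol}(LK)\ge(1-\varepsilon)\operatorname{vol}(K')$.

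Choose $\delta$ so that $1/(128\delta)$ exceeds the thresholds of Theorem A for all members of the list. Restricting packings by $(K',\omega)$ to $LK$ gives $p_k(K,M)\ge1-\varepsilon$. ∎
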